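\documentclass[11pt]{article}
\usepackage{amsmath,amssymb}
\newtheorem{theorem}{Theorem}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newenvironment{proof}[1][Proof]{\noindent\textbf{#1.} }{\ \rule{0.5em}{0.5em}\medskip}
\newcommand{\ep}{\varepsilon}
\newcommand{\spt}{\operatorname{spt}}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\vol}{\operatorname{vol}}
\newcommand{\bx}{\mathbf{x}}
\newcommand{\mass}{\mathbf{M}}
\newcommand{\X}{\mathcal{X}}
\newcommand{\Y}{\mathcal{Y}}

\begin{document}

\title{Counting thin instantons in $G_2$-manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Let $C$ and $C'$ be nearby disjoint coassociative submanifolds for a closed $G_2$-structure. For generic data we prove that the instantons of small volume with boundary on $C\cup C'$ are in bijection with the curves counted by Taubes, so that their weighted number is the Seiberg-Witten invariant of $C$. This is the disjoint case of a conjecture of Leung, Wang and Zhu. The main steps are a compactness theorem and a regularity and uniqueness theorem for associative currents, which allows obstructed limit curves and multiply covered tori.
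\end{abstract}

\tableofcontents

\section{Introduction}

Fukaya and Oh \cite{FO} showed that thin holomorphic strips between two nearby Lagrangian submanifolds are in one-to-one correspondence with gradient flow lines. In $G_2$-geometry the strips are replaced by associative submanifolds, or instantons, and the boundary conditions are given by coassociative submanifolds, or branes \cite{HL,GW}. Leung, Wang and Zhu \cite{LWZ} conjectured that the following question has a positive answer.

\bigskip

\textbf{Problem}: Let $C$ and $C'$ be nearby coassociative submanifolds. Does a weighted count of the instantons of small volume with boundary on $C\cup C'$ give the Seiberg-Witten invariants of $C$?

\bigskip

The reason to expect this is as follows. Let $\Omega$ be a closed $G_2$-structure on a $7$-manifold $M$, and let $\{C_t\}_{|t|<t_0}$ be a smooth family of closed connected embedded coassociative submanifolds. Let $n$ be its normal velocity along $C=C_0$, and let $Z$ be the zero set of $n$. On $C\setminus Z$ the form $\omega=\iota_n\Omega|_C$ is symplectic and $J=|n|^{-1}n\times$ is a compatible almost complex structure. An instanton between $C_0$ and $C_\ep$ should resemble $[0,\ep]\times\Sigma$ for a $J$-holomorphic curve $\Sigma$, and by Taubes \cite{Ta1,Ta2} such curves compute the Seiberg-Witten invariants when $Z=\emptyset$.

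The main theorem of \cite{LWZ}, which is reviewed in \cite{LWZ2} and \cite[\S 2.7]{Jo}, has two parts, both for torsion-free $\Omega$. If the boundaries of a smooth family of instantons converge in $C^1$, then the limit is $J$-holomorphic. Conversely, every regular $J$-holomorphic curve is such a limit. We know of no later improvement. These statements do not yet give a count. One has to show that an arbitrary sequence of small instantons has a limit, and that the construction produces all instantons near this limit; the second point is the $\ep$-regularity problem raised at the end of \cite{LWZ}. Moreover the limit can have multiplicities, since Taubes' count involves multiply covered tori.

We settle these points. An \emph{$\ep$-instanton} will mean an integral current near $C$ which is calibrated by $\Omega$ and has boundary on $C_0\cup C_\ep$ (Definition \ref{def}). We assume nothing about its smoothness or topology.

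\begin{theorem}\label{intro}
Let $\Omega$ be a closed $G_2$-structure and let $\{C_t\}$ be as above.
\begin{enumerate}
\item (Theorem \ref{compact}) If $\ep_i\to0$, every sequence of $\ep_i$-instantons of volume $O(\ep_i)$ has a subsequence which converges on $C\setminus Z$ to a $J$-holomorphic cycle.

\item (Proposition \ref{family}, Theorem \ref{unique}) Let $\Sigma\subset C\setminus Z$ be a closed connected embedded $J$-holomorphic curve, regular or not, with Kuranishi map $\kappa_0$. There are maps $\kappa_\ep$ with $\|\kappa_\ep-\kappa_0\|_{C^1}=O(\ep)$ whose zeros give smooth embedded $\ep$-instantons diffeomorphic to $[0,\ep]\times\Sigma$. Every sequence of instantons collapsing to $\Sigma$ with multiplicity one is eventually of this form. If $\Sigma$ is an $m$-nondegenerate torus, every sequence collapsing to $m\Sigma$ is eventually $m$ times such an instanton.

\item (Theorem \ref{main}) Suppose that $Z=\emptyset$. Let $e\in H_2(C;\mathbb Z)$ satisfy $e\cdot E\geq-1$ for every exceptional sphere $E$, let $\bx$ be a set of $\frac12(e\cdot e+c_1(e))$ points of $C$, and suppose that $(J,\bx)$ is generic. For all small $\ep$, the $\ep$-instantons of class $e$ through $\bx$ are in bijection with the $J$-holomorphic cycles of class $e$ through $\bx$, and their weighted number is $SW_C(e)$.
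\end{enumerate}
\end{theorem}

The condition on $e$ is the usual one in Taubes' theory, and it is empty when $C$ is minimal. Genericity can always be arranged by an arbitrarily small exact perturbation of $\Omega$ which keeps every $C_t$ coassociative (Proposition \ref{perturb}). We do not obtain a count when $Z\neq\emptyset$.

The main difficulty is uniqueness. The domains collapse, the boundary is free on a submanifold of codimension three, and the multiplicity can exceed one, so Allard's theorem does not apply. We instead compare a given instanton with a constructed one, divide the transverse coordinates by the distance between them, and pass to a limit of currents. The limit is a holomorphic cycle in the normal bundle of $\Sigma$. A mean value inequality, uniform in $\ep$, shows that it detects the difference between the two instantons.

Several of the ideas come from earlier work. Our barriers rest on the observation of Harvey and Lawson \cite{HL2} that the squared distance to a submanifold with no calibrated tangent planes is strictly plurisubharmonic. The mean value inequality combines a free boundary monotonicity formula in the style of Gr\"uter and Jost \cite{GJ} with a monotonicity formula of lower dimension above the collapsing scale. Li \cite{Li} uses a formula of the latter kind to prove compactness for associative cycles in collapsing K3 fibrations. Rescaling the normal bundle is the standard way to isolate multiple covers of holomorphic curves \cite{Ta1,We}, and Doan and Walpuski \cite{DW} carry it out for cycles. The choice of a best approximating member of a family follows Allard and Almgren \cite{AA}. Our linear estimate is a Fourier series version of the reflection argument of \cite{FO,LWZ}, but we do not rely on the estimates of \cite{LWZ}.

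The paper is organized in three parts. Section \ref{sec2} reviews the background and proves the mean value inequality and compactness. Section \ref{sec3} solves the instanton equation on thin $3$-manifolds up to a finite dimensional obstruction. Section \ref{sec4} proves uniqueness and carries out the count. An appendix treats genericity.

\section{Instantons between Nearby Branes}\label{sec2}

Throughout, $K$ and $c$ denote positive constants which may change from line to line. They do not depend on $\ep$ or on the instanton, and $\ep>0$ is always small.

\subsection{Review of Calibrated Geometry}

The form $\Omega$ determines a metric $g$ and a cross product, with $\Omega(u,v,w)=g(u\times v,w)$. We identify an oriented $3$-plane $P$ with its unit $3$-vector. Then $\Omega(P)\leq1$, and $P$ is \textbf{associative} if equality holds. A $4$-plane $Q$ is \textbf{coassociative} if $\Omega|_Q=0$. We use the following linear algebra \cite{HL,McL}.
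\begin{enumerate}
\item[(a)] Independent vectors $v_1,v_2$ lie in exactly one associative plane, the span of $v_1,v_2,v_1\times v_2$.
\item[(b)] If $P$ is associative, then $\Omega-\vol_P\in P^*\otimes\Lambda^2(P^\perp)^*$.
\item[(c)] If $Q$ is coassociative, then $Q^\perp$ is closed under $\times$, $Q\times Q\subset Q^\perp$, and $Q^\perp\times Q\subset Q$.
\item[(d)] The tangent space at $P=e_1\wedge e_2\wedge e_3$ to the manifold of associative planes consists of the linear maps $\xi:P\to P^\perp$ with $\sum e_j\times\xi(e_j)=0$.
\end{enumerate}
We write $\dv_PY$ and $\Delta_Pf$ for the traces over $P$ of $\nabla Y$ and of the Hessian of $f$, and $df_P$ for the restriction of $df$ to $P$. If $P$ is associative and $\phi_s$ is the flow of $Y$, then $\Omega(\phi_{s*}P)-|\phi_{s*}P|$ is maximal at $s=0$. Hence
\begin{equation}\label{lie}
(L_Y\Omega)(P)=\dv_PY\qquad\text{for associative }P.
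\end{equation}

Fix a sufficiently small tubular neighborhood $U$ of $C$. For the theory of currents we refer to \cite{Si}.

\begin{definition}\label{def}
An \textbf{$\ep$-instanton} is an integral $3$-current $T$ with compact support in $U$, whose oriented tangent planes are almost everywhere associative, and with $\spt\partial T\subset C_0\cup C_\ep$.
\end{definition}

This includes compact immersed associative submanifolds with boundary. If $M$ is compact, the monotonicity formula shows that the support lies in $U$ automatically once the volume $\mass(T)$ is below a fixed constant. We write $\mu$ for the volume measure of $T$. Inside an integral, $P$ denotes the tangent plane of $T$.

\begin{lemma}\label{stationary}
Let $T$ be an $\ep$-instanton.
\begin{enumerate}
\item If $Y$ is a $C^1$ vector field tangent to $C_0$ and $C_\ep$ along $\spt T$, then $\int\dv_PY\,d\mu=0$.
\item If $f$ is $C^2$ and $\Delta_Pf>0$ for all associative planes at points of $\spt T$, then the maximum of $f$ on $\spt T$ is attained on $C_0\cup C_\ep$.
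\end{enumerate}
\end{lemma}

\begin{proof}
By (\ref{lie}) and $d\Omega=0$, the integral is $T(d\iota_Y\Omega)=\partial T(\iota_Y\Omega)$. This vanishes because $\Omega$ restricts to zero on $C_0$ and $C_\ep$.

For the second part, let $a$ exceed all values of $f$ on $\spt T\cap(C_0\cup C_\ep)$. Take $Y=\chi(f)\nabla f$, where $\chi=0$ on $(-\infty,a]$ and $\chi'>0$ on $(a,\infty)$. The first part gives $\int\chi(f)\Delta_Pf\,d\mu\leq0$, so $f\leq a$ on $\spt T$.
\end{proof}

A \textbf{$J$-holomorphic cycle} in an almost complex manifold is a locally integral $2$-cycle whose tangent planes are almost everywhere positively oriented complex lines. If it has compact support, it is a finite sum $\sum m_j\Sigma_j$, where the $m_j$ are positive integers and the $\Sigma_j$ are distinct images of closed connected Riemann surfaces under simple $J$-holomorphic maps. This is due to \cite{RT,DSS}; see \cite[Proposition 4.4]{DW}.

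\subsection{Review of the Gromov Invariant}\label{taubes}

Suppose that $Z=\emptyset$, and orient $C$ by $\omega^2$. Put $d(e)=\frac12(e\cdot e+c_1(e))$. We consider classes $e$ with $d(e)\geq0$ such that
\begin{equation}\label{exc}
e\cdot E\geq-1\quad\text{for every embedded symplectic sphere $E$ with }E\cdot E=-1.
\end{equation}
Such spheres are called exceptional. Let $\bx\subset C$ consist of $d(e)$ points. Let $\mathcal H(e,\bx)$ be the set of $J$-holomorphic cycles $\sum m_j\Sigma_j$ of class $e$ in which the $\Sigma_j$ are embedded and disjoint, $\Sigma_j$ contains exactly $d([\Sigma_j])$ points of $\bx$, and $m_j=1$ unless $\Sigma_j$ is a torus of square zero.

An embedded curve $\Sigma$ has a real linear Cauchy-Riemann operator $D$ on its normal bundle $N$, of index $2d([\Sigma])$. It is \textbf{regular} if $D$ is onto. If it contains $d([\Sigma])$ points of $\bx$, it is \textbf{nondegenerate} if $D\oplus\mathrm{ev}$ is bijective, where $\mathrm{ev}$ is evaluation at these points. A torus of square zero is \textbf{$m$-nondegenerate} if the pullback of $D$ to every unbranched cover of degree at most $m$ is injective.

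A nondegenerate curve has a sign $r(\Sigma,1)=\pm1$. It compares the trivialization of the determinant line of $D\oplus\mathrm{ev}$ with the orientation obtained by deforming $D$ to a complex linear operator. For a torus, Taubes defines integers $r(\Sigma,m)$ as universal functions of $m$ and of the signs of the four twists of $D$ by real line bundles.

\begin{theorem}[Taubes \cite{Ta1,Ta2}; for (1) see also \cite{MS}]\label{SWGr}
There is a residual set of pairs $(J,\bx)$, with $J$ compatible with $\omega$, for which the following hold. We call these pairs \textbf{generic}.
\begin{enumerate}
\item A simple curve of genus $\gamma$ and class $b$ which contains $k\geq 0$ points of $\bx$ has $k\leq c_1(b)+\gamma-1$.
\item The set $\mathcal H(e,\bx)$ is finite. In each of its elements every $\Sigma_j$ is nondegenerate, and every torus $\Sigma_j$ of square zero is $m_j$-nondegenerate.
\item $\sum_{\mathcal H(e,\bx)}\prod_jr(\Sigma_j,m_j)=SW_C(e)$.
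\end{enumerate}
Here $SW_C(e)$ is the invariant of the canonical $\mathrm{Spin}^c$ structure twisted by the Poincar\'e dual of $e$, taken in the chamber of $\omega$ if $b^+(C)=1$.
\end{theorem}

We also need the following standard dimension count (cf.\ \cite{Ta1,McD}).

\begin{lemma}\label{dimcount}
If $(J,\bx)$ is generic, every $J$-holomorphic cycle of class $e$ whose support contains $\bx$ belongs to $\mathcal H(e,\bx)$.
\end{lemma}

\begin{proof}
Let $\Sigma_j$ have class $e_j$ and genus $\gamma_j$, and contain $k_j$ of the points. The adjunction formula reads $e_j^2-c_1(e_j)+2-2\gamma_j=2\delta_j$, where $\delta_j\geq0$ vanishes exactly when $\Sigma_j$ is embedded. Theorem \ref{SWGr}(1) gives $k_j\leq d(e_j)-\delta_j$ and $e_j^2\geq\gamma_j-1+2\delta_j$. So $e_j^2\geq0$ unless $\Sigma_j$ is an exceptional sphere. Put
\[
b_j=(m_j-1)\bigl(2d(e_j)+m_je_j^2\bigr)+m_j\sum_{l\neq j}m_l\,e_l\cdot e_j .
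\]
If $e_j^2\geq0$, every term is nonnegative. For an exceptional sphere, $b_j=m_j(e\cdot e_j+1)\geq0$ by (\ref{exc}). On the other hand $d(e)\leq\sum k_j$, so
\[
\sum b_j=2d(e)-2\sum d(e_j)\leq-2\sum\delta_j .
\]
Thus $b_j=\delta_j=0$ and $k_j=d(e_j)$ for all $j$. A component with $e_j^2\geq0$ is therefore disjoint from the others, and it has $m_j=1$ unless $e_j^2=c_1(e_j)=0$, in which case it is a torus. An exceptional component satisfies $\sum_{l\neq j}m_l\,e_l\cdot e_j=m_j-1$. If two of these met, each would have smaller multiplicity than the other. So they are disjoint and have multiplicity one.
\end{proof}

\subsection{Confinement and a Mean Value Inequality}

We continue to assume $Z=\emptyset$. Parametrize the $C_t$ by $C$ so that $\partial_t$ is normal to each $C_t$. Let $W$ be the orthogonal complement of $n$ in the normal bundle of $C$. The normal exponential map of the $5$-manifold $\mathcal C=\bigcup C_t$, together with parallel transport in $t$, gives coordinates
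\[
(t,x,w),\qquad x\in C,\quad w\in W_x,
\]
in which $C_s=\{t=s,\ w=0\}$. Along $\mathcal C$ the three factors are orthogonal. Put $\pi(t,x,w)=x$. The form $\Omega$ restricts to $dt\wedge\omega_t$ on $\mathcal C$, where $\omega_t$ is closed and $\omega_0=\omega$. The radial homotopy in $w$ gives
\begin{equation}\label{beta}
\Omega=dt\wedge\omega_t+d\beta,\qquad|\beta|\leq K|w|.
\end{equation}
We take components of $w$ in local orthonormal frames. No associative plane is tangent to $C$, so on $U$
\begin{equation}\label{free}
|dt_P|^2+|dw_P|^2\geq c\qquad\text{for associative }P.
\end{equation}
Write $\partial T=\partial_\ep T-\partial_0T$, with $\partial_sT$ supported in $C_s$. The \textbf{class} of $T$ is $[\partial_0T]\in H_2(C;\mathbb Z)$. For almost every $s\in(0,\ep)$ the slice $T_s$ of $T$ at $t=s$ is an integral cycle, and
\begin{equation}\label{slices}
T_s-\partial_0T=\partial\bigl(T\llcorner\{t<s\}\bigr).
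\end{equation}

\begin{lemma}\label{lens}
An $\ep$-instanton of class $e$ satisfies
\[
\spt T\subset\{|w|^2\leq t(\ep-t)\},\qquad
\mass(T)=T(dt\wedge\omega_t)=\int_0^\ep[\omega_t]\cdot e\;dt .
\]
\end{lemma}

\begin{proof}
The function $f=|w|^2+t(t-\ep)$ vanishes on $C_0\cup C_\ep$. By (\ref{free}), for associative $P$,
\[
\Delta_Pf\geq2|dt_P|^2+2|dw_P|^2-K(|t|+|w|+\ep)\geq c .
\]
So $f\leq0$ on $\spt T$ by Lemma \ref{stationary}. Next, $\mass(T)=T(\Omega)$ and $\partial T(\beta)=0$. The volume formula now follows from (\ref{beta}) and (\ref{slices}).
\end{proof}

In particular the volume in a fixed class is $O(\ep)$. The next estimate is the basis of both compactness and uniqueness.

\begin{proposition}\label{mean}
Let $T$ be an $\ep$-instanton. Let $q\geq0$ be a function and $Y$ a vector field tangent to $C_0$ and $C_\ep$, both of class $C^1$ near $\spt T$. Suppose that on $\spt T$
\[
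|\nabla q-2Y|\leq\Lambda q,\qquad\dv_PY\geq-\Lambda q .
\]
There are $K,r_0>0$, depending only on $\Lambda$, $\Omega$ and $\{C_t\}$, such that for $p\in\spt T$ and $K\ep\leq r\leq r_0$,
\[
q(p)\leq\frac K{\ep r^2}\int_{\pi^{-1}B_r(\pi(p))}q\,d\mu .
\]
\end{proposition}

\begin{proof}
Let $\psi\geq0$ be a function whose gradient is tangent to $C_0$ and $C_\ep$. Apply Lemma \ref{stationary} to $q\nabla\psi-2\psi Y$. We get
\begin{equation}\label{sub}
\int q\,\bigl(\Delta_P\psi+\Lambda|\nabla\psi|+2\Lambda\psi\bigr)\,d\mu\geq0 .
\end{equation}
Let $s\geq0$ be smooth. Suppose that, for $r$ in some interval, $\nabla s$ is tangent to $C_0$ and $C_\ep$ on $\{s\leq r^2\}$, and that
\[
\Delta_Ps\geq2k-Kr,\qquad|\nabla s|^2\leq4s(1+Kr)\qquad\text{on }\spt T\cap\{s\leq r^2\}.
\]
Put $I(r)=\int_{\{s<r^2\}}q\,d\mu$. In (\ref{sub}) let $\psi$ run through smooth convex functions of $s$ tending to $(r^2-s)_+$. For almost every $r$ this gives
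\[
2r(1+Kr)I'(r)\geq(2k-Kr)I(r).
\]
As $I$ is nondecreasing, $e^{Kr}r^{-k}I(r)$ is nondecreasing on the interval. We use three choices of $s$.

(i) \emph{Interior balls.} Take $s=\operatorname{dist}(\cdot,p)^2$ and $k=3$, for $r<\operatorname{dist}(p,C_0\cup C_\ep)$.

(ii) \emph{Boundary balls.} Let $p'=(t',x',0)$ with $t'\in\{0,\ep\}$. Take
\[
s=|\partial_t|^2_{p'}\,(t-t')^2+\operatorname{dist}_{C_{t'}}(x,x')^2+|w|^2 .
\]
Its gradient is tangent to $C_{t'}$ and its Hessian at $p'$ is $2g$. For $r\leq c\ep$ the set $\{s\leq r^2\}$ misses the other brane. So we may take $k=3$ for these $r$.

(iii) \emph{Cylinders.} Let $x_0=\pi(p)$ and take $s=\operatorname{dist}_C(x,x_0)^2+|w|^2$. Its gradient is tangent to every $C_t$. Its Hessian at $(0,x_0,0)$ is twice the orthogonal projection to $n^\perp$, whose trace over any $3$-plane is at least $4$. For $r\geq\ep$, the set $\spt T\cap\{s\leq r^2\}$ lies within $Kr$ of this point. So we may take $k=2$ for $\ep\leq r\leq r_0$.

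Since no associative plane is tangent to a brane, $\mu(C_0\cup C_\ep)=0$. By continuity we may therefore assume that $\delta=\operatorname{dist}(p,C_0\cup C_\ep)$ is positive and that $T$ has density at least one at $p$. By Lemma \ref{lens}, $\delta\leq K\ep$. Choice (i) gives $q(p)\leq K\delta^{-3}\int_{B_\delta(p)}q\,d\mu$. If $3\delta<c\ep$, we also apply (ii) at the nearest point $p'$ of $C_0\cup C_\ep$, between the radii $3\delta$ and $c\ep$. In either case
\[
q(p)\leq K\ep^{-3}\int_{B_{K\ep}(p)}q\,d\mu .
\]
Finally apply (iii) between the radii $K\ep$ and $r$.
\end{proof}

\subsection{Compactness}

The following lemma will be used twice.

\begin{lemma}\label{slicing}
Let $T_i$ be $\ep_i$-instantons with $\ep_i\to0$. Let $\rho_i$ be $C^2$ maps to a $4$-manifold which send $\spt T_i$ into a fixed compact set, and suppose that
\[
\int\bigl(|\Lambda^2(d\rho_i)_P|+|\Lambda^3(d\rho_i)_P|\bigr)\,d\mu_i\leq K\ep_i .
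\]
Along a subsequence, $\rho_{i*}\partial_0T_i$ converges to an integral cycle $S$ in the same homology class, and
\[
\ep_i^{-1}T_i(dt\wedge\rho_i^*\alpha)\to S(\alpha)\qquad\text{for every smooth $2$-form }\alpha .
\]
\end{lemma}

\begin{proof}
Let $R_{i,s}$ be the image under $\rho_i$ of the slice of $T_i$ at $t=s$. By the coarea formula $\int_0^{\ep_i}\mass(R_{i,s})\,ds\leq K\ep_i$, so $\mass(R_{i,s_i})\leq K$ for some $s_i$. By the Federer-Fleming theorem a subsequence of the $R_{i,s_i}$ converges in the flat norm to an integral cycle $S$, and is eventually homologous to it. By (\ref{slices}), $R_{i,s}-\rho_{i*}\partial_0T_i$ bounds an integral current of mass at most $K\ep_i$ for almost every $s$. Hence $\rho_{i*}\partial_0T_i\to S$, and $R_{i,s}(\alpha)\to S(\alpha)$ uniformly in $s$. Now average over $s$.
\end{proof}

In the next theorem $n$ is allowed to have zeros.

\begin{theorem}\label{compact}
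Let $T_i$ be $\ep_i$-instantons with $\ep_i\to0$ and $\mass(T_i)\leq\Lambda\ep_i$. There is a $J$-holomorphic cycle $S$ in $C\setminus Z$ with $\int_S\omega\leq\Lambda$ such that, along a subsequence and locally away from $Z$,
\[
\partial_0T_i\to S,\qquad\ep_i^{-1}\mu_i\to S\llcorner\omega,\qquad\spt T_i\to\spt S,
\]
as currents, as measures, and in the Hausdorff sense respectively.
\end{theorem}

\begin{proof}
\emph{Case (i): $Z=\emptyset$.} Apply Lemma \ref{slicing} with $\rho_i=\pi$ to obtain $S$. Lift $\ep_i^{-1}\mu_i$ to the bundle of oriented $3$-planes by the tangent planes of $T_i$. A subsequence converges to a measure $\mathbf v$, which lies over $C$ by Lemma \ref{lens}. The same lemma gives
\begin{equation}\label{defect}
\int\bigl(1-(dt\wedge\omega)(P)\bigr)\,d\mathbf v=0 .
\end{equation}
Along $C$, the form $dt\wedge\omega$ is the product of the unit covector dual to $e_1=n/|n|$ and the Hermitian form of $J$. By Wirtinger's inequality the integrand in (\ref{defect}) is nonnegative, and it vanishes only for $P=e_1\wedge v\wedge Jv$ with $v\in TC$. So $\mathbf v$ is carried by these planes, and
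\[
S(\alpha)=\int|n|^{-1}\alpha(v,Jv)\,d\mathbf v .
\]
Thus $S$ annihilates forms of type $(2,0)$, and $S(f\omega)=\int f\,d\mathbf v$. It follows that $S$ is $J$-holomorphic and that $\ep_i^{-1}\mu_i\to S\llcorner\omega$. In particular each point of $\spt S$ is a limit of points of $\spt T_i$. Conversely, by Proposition \ref{mean} with $q=1$ and $Y=0$, every ball about such a limit point has positive measure for $S\llcorner\omega$.

\emph{Case (ii): $Z\neq\emptyset$.} Let $y$ be the fibre coordinate of the normal bundle of $C$. Then $C_\ep=\{y=\ep n_\ep\}$, with $n_\ep$ bounded in $C^2$. As in Lemma \ref{lens}, the function $f_0=\langle y,y-\ep n_\ep\rangle$ vanishes on both branes and has $\Delta_Pf_0\geq c$ for associative $P$. Hence $|y|\leq K\ep$ on $\spt T$.

The coordinates $(t,x,w)$ exist near any compact subset of $C\setminus Z$. Let $\chi$ be a cutoff function supported in their domain and equal to $1$ near this subset, and let $f$ be the function of Lemma \ref{lens}. On $\spt T\cap\spt\chi$, the functions $f,f_0$ and their gradients are $O(\ep)$. So $\Delta_P(\chi f+(1-\chi)f_0)\geq c-K\ep>0$, and the confinement of Lemma \ref{lens} holds where $\chi=1$.

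The proof of Proposition \ref{mean} and the proof of convergence in Lemma \ref{slicing} are local in $C$, so they apply in this region. For a cutoff function $\eta$ supported there,
\[
T\bigl(\eta\,(\Omega-dt\wedge\omega_t)\bigr)=-T(d\eta\wedge\beta)=O(\ep^2).
\]
Therefore (\ref{defect}) holds with the weight $\eta$, and the argument of Case (i) applies locally. We finish by exhausting $C\setminus Z$ and taking a diagonal subsequence.
\end{proof}

\section{Instanton Equation on Thin 3-manifolds}\label{sec3}

Let $\Sigma\subset C\setminus Z$ be a closed connected embedded $J$-holomorphic curve with normal bundle $N$. Until Section \ref{counting} everything takes place near $\Sigma$, where the results for $Z=\emptyset$ are available. The normal exponential map of $\Sigma$ in $C$ and parallel transport of $W$ give coordinates
\[
(t,z,V),\qquad z\in\Sigma,\quad V=(u,w)\in N_z\oplus W_z .
\]

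\subsection{The Equation for Graphs}

\begin{lemma}\label{evolution}
The graph of a $C^1$-small section $V(t,z)$ is associative at a point if and only if, at this point,
\begin{equation}\label{eq}
\partial_tV=F(t,V).
\end{equation}
Here $F=(F^u,F^w)$ is a smooth function of $t$, $z$, $V$ and $\nabla_zV$ with the following properties.
\begin{enumerate}
\item $F^u(t,u,0)=0$ for every section $u$, and $F^w(0,u,0)=0$ is the equation for the graph of $u$ in $C$ to be $J$-holomorphic.
\item The linearization of $F(0,\cdot)$ at $V=0$ is
\[
(u,w)\mapsto(D^*w+B_1w,\ Du+B_2w),
\]
where $B_1,B_2$ have order zero and $D$ is the normal Cauchy-Riemann operator, under a bundle isomorphism $\Lambda^{0,1}\Sigma\otimes N\cong W|_\Sigma$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $v_1,v_2$ span the tangent plane to the slice of the graph at fixed $t$. The span of $v_1,v_2,v_1\times v_2$ is close to $\mathbb Rn\oplus T\Sigma$, so it contains a unique vector $\partial_t+F$ with $F$ in $N\oplus W$. By (a) this gives (\ref{eq}). If $w\equiv0$ on the slice, then $v_1\times v_2$ is normal to $C_t$ by (c), so $F^u=0$. If also $t=0$, then $F^w=0$ says that $v_1\times v_2$ is parallel to $n$, that is, $v_1,v_2$ span a complex line.

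Let $e_1=n/|n|$ and let $e_2,e_3$ be an oriented orthonormal basis of $T\Sigma$. By (d), the principal part of the linearization is $|n|\sum_{j=2,3}e_1\times(e_j\times\nabla_jV)$. For $0\neq\xi\in T\Sigma$, the map $V\mapsto e_1\times(\xi\times V)$ is skew and invertible, and by (c) it exchanges $N$ and $W$. So the principal part is elliptic, off-diagonal, and formally self-adjoint up to terms of order zero. This gives the stated form, with $D$ the linearization of $F^w(0,u,0)$.

In particular $F^w(0,u,0)$ is a submersive defining function for the set of $J$-complex $1$-jets of sections of $N$. The linearizations of any two such functions differ by a bundle isomorphism, which identifies $D$ with the normal operator.
\end{proof}

The boundary condition is $w=0$ at $t=0$ and $t=\ep$.

\subsection{Estimates for the Linear Model}

Fix an integer $k\geq8$, and write $H^k$ for the Sobolev spaces on $\Sigma$. Let $\X$ and $\Y$ be the Hilbert spaces of sections of $N\oplus W$ over $[0,\ep]\times\Sigma$ with norms
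\[
\|V\|_\X^2=\frac1\ep\int_0^\ep\bigl(\|V\|_{H^{k+1}}^2+\|\partial_tV\|_{H^k}^2\bigr)dt,\qquad
\|V\|_\Y^2=\frac1\ep\int_0^\ep\|V\|_{H^k}^2\,dt,
\]
where elements of $\X$ satisfy the boundary condition. A bar denotes the average over $t$. Integrating $\partial_tV$ gives
\begin{equation}\label{sup}
\sup_t\|V(t)-\bar V\|_{H^k}\leq\ep\|V\|_\X,\qquad\sup_t\|w(t)\|_{H^k}\leq\ep\|V\|_\X .
\end{equation}
Hence $\|V\|_\X$ bounds $\sup_t\|V(t)\|_{C^{k-2}(\Sigma)}$, uniformly in $\ep$.

Split $\X=H^{k+1}(N)\oplus\X'$ and $\Y=H^k(W)\oplus\Y'$. Here the first summands are independent of $t$, while $\X'=\{\bar u=0\}$ and $\Y'=\{\bar w=0\}$. Our model operator is
\[
L_D(u,w)=(\partial_tu-D^*w,\ \partial_tw-Du).
\]

\begin{lemma}\label{linear}
$L_D=(-D)\oplus L'$, where $L':\X'\to\Y'$ has an inverse bounded independently of $\ep\leq1$. The same holds if $D$ is changed by a term of order zero.
\end{lemma}

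\begin{proof}
Put $\lambda_j=\pi j/\ep$ for $j\geq1$. Expand elements of $\X'$ as $\sum(u_j\cos\lambda_jt,\ w_j\sin\lambda_jt)$, and elements of $\Y'$ as $\sum(-a_j\sin\lambda_jt,\ b_j\cos\lambda_jt)$. The boundary condition allows us to differentiate term by term. Then $L'$ becomes
\[
(a_j,b_j)=(\lambda_j+Q)(u_j,w_j),\qquad Q(u,w)=(D^*w,-Du).
\]
The operator $Q$ is elliptic and skew-adjoint on $\Sigma$, so $\lambda_j+Q$ is invertible. Define the Sobolev norms by powers of $1+Q^*Q$. Then
\[
\|(\lambda_j+Q)V\|_{H^k}^2=\lambda_j^2\|V\|_{H^k}^2+\|QV\|_{H^k}^2 .
\]
Since $\lambda_j\geq1$, summing over $j$ proves the lemma.
\end{proof}

\subsection{Perturbation Argument}

Let $\Pi$ be the $L^2$ projection to $\ker D$, and let $\mathbb B$ be a small closed ball about $0$ in $\ker D$. The \textbf{Kuranishi family} of $\Sigma$ is the unique small solution of
\[
F^w(0,u_\sigma,0)=\kappa_0(\sigma)\in\ker D^*,\qquad\Pi u_\sigma=\sigma\in\mathbb B .
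\]
It satisfies $u_\sigma=\sigma+O(|\sigma|^2)$ and $\kappa_0(\sigma)=O(|\sigma|^2)$. The zeros of $\kappa_0$ are the $J$-holomorphic curves near $\Sigma$.

\begin{proposition}\label{family}
If $\mathbb B$ is small, then for all small $\ep$ there are $V_{\ep,\sigma}\in\X$ and $\kappa_\ep(\sigma)\in\ker D^*$, smooth in $\sigma\in\mathbb B$, such that
\begin{equation}\label{modified}
\partial_tV_{\ep,\sigma}=F(t,V_{\ep,\sigma})-(0,\kappa_\ep(\sigma)),
\end{equation}
\begin{equation}\label{close}
\|V_{\ep,\sigma}-(u_\sigma,0)\|_{C^1(\mathbb B,\X)}+\|\kappa_\ep-\kappa_0\|_{C^1(\mathbb B)}\leq K\ep .
\end{equation}
The sections $V_{\ep,\sigma}$ are uniformly bounded in $C^4([0,\ep]\times\Sigma)$, and tend to $0$ in $C^1$ as $(\ep,\sigma)\to0$. If $\kappa_\ep(\sigma)=0$, the graph $A_{\ep,\sigma}$ of $V_{\ep,\sigma}$ is a smooth embedded $\ep$-instanton.
\end{proposition}

\begin{proof}
On a small ball in $\X\oplus\ker D^*$ define
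\[
G(V,\kappa)=\bigl(\partial_tV-F(t,V)+(0,\kappa),\ \Pi\bar u\bigr)\in\Y\oplus\ker D .
\]
Define $G_0$ in the same way with $F(0,V)$ in place of $F(t,V)$.

Apply up to $k$ derivatives in $z$ to $F(t,V)$, or to one of its Fr\'echet derivatives. In each resulting product at most one factor has order greater than $k/2+1$. That factor is bounded in the normalized $L^2$ norm, and the others are bounded in $L^\infty$ by (\ref{sup}). So on a ball of fixed radius, $G$ and $G_0$ are smooth and bounded in $C^3$ uniformly in $\ep$. Since $0\leq t\leq\ep$, the same argument gives $\|G-G_0\|_{C^2}\leq K\ep$.

We have $G_0(0)=0$. By Lemma \ref{evolution} and the second inequality in (\ref{sup}), $dG_0(0)$ differs by $O(\ep)$ from
\[
(V,\kappa)\mapsto\bigl(L_DV+(0,\kappa),\ \Pi\bar u\bigr).
\]
This map has a uniformly bounded inverse by Lemma \ref{linear}. By the inverse function theorem, $G$ and $G_0$ have inverses on a ball of fixed radius, and these differ by $O(\ep)$ in $C^1$. Set $(V_{\ep,\sigma},\kappa_\ep(\sigma))=G^{-1}(0,\sigma)$. Since $F^u(0,u,0)=0$, we have $G_0^{-1}(0,\sigma)=((u_\sigma,0),\kappa_0(\sigma))$. This proves (\ref{close}).

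By (\ref{sup}), the $z$-derivatives of $V_{\ep,\sigma}$ up to order $k-2$ are uniformly bounded and tend to zero with $(\ep,\sigma)$. Equation (\ref{modified}) expresses each $t$-derivative through $z$-derivatives, which gives the $C^4$ and $C^1$ statements. Smoothness up to the boundary follows by elliptic regularity, since the coassociative boundary condition is elliptic \cite{GW}.
\end{proof}

\begin{corollary}
The curve $\Sigma$ is a limit as $\ep\to0$ of smooth embedded $\ep$-instantons in each of the following cases.
\begin{enumerate}
\item $\Sigma$ is regular. The boundary curves are then within $O(\ep)$ of $\Sigma$ in every $C^l$ norm.
\item $D$ has index zero, and $0$ is an isolated zero of $\kappa_0$ of nonzero degree.
\end{enumerate}
\end{corollary}

\begin{proof}
In the first case $\kappa_\ep\equiv0$. Take $\sigma=0$ and note that $k$ is arbitrary. In the second case, (\ref{close}) shows that $\kappa_\ep$ has a zero in any given ball about $0$ once $\ep$ is small.
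\end{proof}

\section{Proof of the Main Theorem}\label{sec4}

We say that $\ep_i$-instantons $T_i$ \textbf{collapse to $m\Sigma$} if $\ep_i\to0$, $\spt T_i\to\Sigma$ in the Hausdorff distance, and $\partial_0T_i$ has degree $m\geq1$ over $\Sigma$. By Lemma \ref{lens}, $\mass(T_i)\leq K\ep_i$.

\subsection{Height Estimates}

Fix such a sequence and a sequence $\sigma_i\to0$ in $\mathbb B$. We drop the index $i$, and $o(1)$ refers to $i\to\infty$. Write $A=A_{\ep,\sigma}$ and $\kappa=\kappa_\ep(\sigma)$.

In this subsection and the next we replace the coordinate $V$ by $V-V_{\ep,\sigma}(t,z)$, and still call it $V=(u,w)$. This makes sense on the slab $0\leq t\leq\ep$, which contains $\spt T$; we extend it arbitrarily in $C^4$ beyond the slab. The change of coordinates is bounded in $C^4$ on the slab and tends to the identity in $C^1$. Now $A=\{V=0\}$, the equations of $C_0$ and $C_\ep$ are unchanged, and (\ref{free}) still holds. We use finitely many charts of $\Sigma$ with orthonormal frames of $N$ and $W$, and write $V^a$ for the components of $V$.

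\begin{lemma}\label{geometry}
The mean curvature of $A$ is $O(|\kappa|)$, and its conormal along $\partial A$ is normal to $C_0\cup C_\ep$.
\end{lemma}

\begin{proof}
By (\ref{modified}), $TA$ is within $K|\kappa|$ in $C^1$ of a field of associative planes. Let $\nu$ be a local normal field of $A$ which is bounded in $C^1$. By (b), $\iota_\nu\Omega|_A$ is $O(|\kappa|)$ in $C^1$. By (\ref{lie}),
\[
\dv_{TA}\nu=(d\iota_\nu\Omega)(TA)+O(|\kappa|)=O(|\kappa|).
\]
This is the first claim. In the original coordinates, $w\equiv0$ on $\partial A$, so $\partial_tu=F^u=0$ there. Hence the tangent vector $\partial_t+\partial_tV_{\ep,\sigma}$ is normal to the brane.
\end{proof}

Along $A$, let $\nu_a$ be the component of $\partial/\partial V^a$ normal to $A$, and let $g_{ab}(t,z)=\langle\nu_a,\nu_b\rangle$. Define
\[
q=g_{ab}V^aV^b+|\kappa|^2,\qquad h=\max_{\spt T}\sqrt q .
\]
The function $q$ does not depend on the frame and is comparable to $|V|^2+|\kappa|^2$. We have $h\to0$.

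\begin{proposition}\label{height}
We have
\[
h^2\leq\frac K\ep\int q\,d\mu,\qquad\int|dV_P|^2\,d\mu\leq K\ep h^2,\qquad\max_{\spt T}|w|=o(h).
\]
\end{proposition}

\begin{proof}
We may assume $h>0$, since otherwise $T$ is supported in $A$. In a chart, extend $\nu_a$ with coefficients independent of $V$, and put $Y=V^a\nu_a$. We have $\nu_a=g_{ab}\nabla V^b+O(|V|)$, so $\nabla q=2Y+O(|V|^2)$.

Any $3$-plane $P$ lies within $K|dV_P|$ of $\ker dV$. Comparing with the value for $TA$ at $V=0$, and using Lemma \ref{geometry}, we find
\begin{equation}\label{lap}
|\dv_P\nu_a|+|\Delta_PV^a|\leq K\bigl(|\kappa|+|V|+|dV_P|\bigr).
\end{equation}
It follows that
\begin{equation}\label{div}
\dv_PY\geq g_{ab}\langle dV^a_P,dV^b_P\rangle-K|V|\bigl(|\kappa|+|V|+|dV_P|\bigr)\geq c|dV_P|^2-Kq .
\end{equation}
On $C_0\cup C_\ep$ only the $u$-components occur in $Y$. By the second part of Lemma \ref{geometry}, the corresponding $\nu_a$ are combinations of $\partial_u$ and $\partial_z$ there. So $Y$ is tangent to the branes. The fields $Y$ from two charts differ by $O(|V|^2)$, so all these properties survive when we patch them by a partition of unity on $\Sigma$. Proposition \ref{mean} with $r=r_0$ now gives the first estimate. Integrating (\ref{div}) gives the second.

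For the third, fix $\delta\in(0,1)$ and consider
\[
f=|w|^2+\delta|u|^2+\Lambda h^2\,t(t-\ep).
\]
By (\ref{lap}),
\begin{align*}
\Delta_Pf&\geq2|dw_P|^2+2\delta|du_P|^2-Kh(h+|dV_P|)+\Lambda h^2\bigl(2|dt_P|^2-K\ep\bigr)\\
&\geq|dw_P|^2+\Lambda h^2|dt_P|^2-K\delta^{-1}h^2-K\Lambda\ep h^2 .
\end{align*}
Take $\Lambda$ to be a large fixed multiple of $\delta^{-1}$. For large $i$ we have $\Lambda h^2\leq1$, and (\ref{free}) shows that $\Delta_Pf>0$ for associative $P$. On $\spt T\cap(C_0\cup C_\ep)$ we have $f\leq K\delta h^2$. By Lemma \ref{stationary},
\[
|w|^2\leq K\delta h^2+\Lambda\ep^2h^2\qquad\text{on }\spt T .
\]
Let $i\to\infty$ and then $\delta\to0$.
\end{proof}

\subsection{Rescaling the Normal Bundle}

Suppose that $h>0$ for all $i$. After passing to a subsequence, $\kappa/h\to\kappa_\infty\in\ker D^*$. In a holomorphic coordinate $z=z^1+\sqrt{-1}z^2$ and a unitary frame of $N$, we can write
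\[
Du+\kappa_\infty=a^1\partial_1u+a^2\partial_2u+bu+\kappa_\infty=a(z)\bigl(\partial_{\bar z}u+\gamma(z,u)\bigr).
\]
Here $a(z)$ is an invertible real linear map and $\gamma$ is real affine in $u$. Let $J_*$ be the almost complex structure on the total space of $N$ whose $(1,0)$-forms are spanned by $dz$ and $du+\gamma\,d\bar z$. Its complex lines are the tangent planes to the fibres and the $1$-jets which satisfy $Du+\kappa_\infty=0$. So it is globally defined, and the projection $N\to\Sigma$ is holomorphic. Let $\alpha_\Sigma$ be the area form of $\Sigma$, and put
\[
\rho(t,z,u,w)=(z,u/h)\in N .
\]

\begin{proposition}\label{blowup}
Along a subsequence there is a compactly supported $J_*$-holomorphic cycle $S$ in $N$, of degree $m$ over $\Sigma$, such that for all smooth functions $f$ on $N$,
\begin{equation}\label{measure}
\frac1\ep\int f\circ\rho\;d\mu\to S(f|n|\alpha_\Sigma).
\end{equation}
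\end{proposition}

\begin{proof}
\emph{Step 1: the limit.} The fibres of $N$ have dimension two, so a form on $N$ contains at most two factors $du^a$. Hence
\[
|\Lambda^2d\rho_P|+|\Lambda^3d\rho_P|\leq K\bigl(1+h^{-2}|dV_P|^2\bigr).
\]
By Proposition \ref{height}, Lemma \ref{slicing} applies. It gives an integral cycle $S$ of degree $m$ with
\begin{equation}\label{limit}
\ep^{-1}T(dt\wedge\rho^*\alpha)\to S(\alpha).
\end{equation}
By (b) and (c), the value of $\Omega$ at points of $\Sigma$, in the original coordinates, is $|n|\,dt\wedge\alpha_\Sigma+\Xi$, where
\[
\Xi=|n|\,dt\wedge du^1\wedge du^2+\sum_adw^a\wedge\zeta_a .
\]
Each $\zeta_a$ is a combination of the forms $dt\wedge dw^b$ and $dz^j\wedge du^b$, with coefficients depending on $z$. We use this formula to define $\Xi$ in the new coordinates. Then on $\spt T$
\[
1=\Omega(P)=|n|(dt\wedge\alpha_\Sigma)(P)+O(|dV_P|^2)+o(1).
\]
Together with (\ref{limit}) and Proposition \ref{height}, this proves (\ref{measure}).

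From now on $f$ has compact support over one chart, and $\tilde f=f\circ\rho$. Note that $\int|dV_P|\,d\mu\leq K\ep h$ by the Cauchy-Schwarz inequality.

\emph{Step 2: the tangent planes are complex.} An associative plane with $|dV_P|$ small is a graph over $(t,z^1,z^2)$, say with slopes $\xi_0,\xi_1,\xi_2$. Subtract equation (\ref{modified}) for $A$ from equation (\ref{eq}) for $P$. Taylor's formula and Lemma \ref{evolution} give
\[
|\xi_0^w-a^1\xi_1^u-a^2\xi_2^u-bu-\kappa|\leq R,\qquad
R=K|w|+o(1)\bigl(|V|+|dV_P|\bigr)+K|dV_P|^2 .
\]
Thus the $W$-valued form
\[
\Theta=dw\wedge dz^1\wedge dz^2-dt\wedge\bigl(a^1du\wedge dz^2+a^2dz^1\wedge du+(bu+\kappa)\,dz^1\wedge dz^2\bigr)
\]
satisfies $|\Theta(P)|\leq KR$. This bound is trivially true when $|dV_P|$ is not small. By Proposition \ref{height}, $T(\tilde f\Theta)=o(\ep h)$. Since $w=0$ on $\spt\partial T$, we also have
\[
|T(\tilde f\,dw\wedge dz^1\wedge dz^2)|=|T(w\,d\tilde f\wedge dz^1\wedge dz^2)|\leq o(h)\int h^{-1}|dV_P|\,d\mu=o(\ep h).
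\]
Divide by $\ep h$ and use (\ref{limit}). We obtain $S(f\theta)=0$, where
\[
\theta=a^1du\wedge dz^2+a^2dz^1\wedge du+(bu+\kappa_\infty)\,dz^1\wedge dz^2
=a\Bigl(\tfrac{\sqrt{-1}}2\,dz\wedge(du+\gamma\,d\bar z)\Bigr).
\]
So the $(2,0)$-forms of $J_*$ vanish on almost every tangent plane of $S$. These planes are therefore complex lines, possibly with the wrong orientation.

\emph{Step 3: the orientation is positive.} We claim that for large $i$ and every associative $P$ at a point of $\spt T$,
\begin{equation}\label{positive}
\Xi(P)\geq-Kq .
\end{equation}
At such a point, $\ker dV$ lies within $K\sqrt q$ of an associative plane $P_0$. The annihilator of $P_0$ has a basis $\eta^a=dV^a+O(\sqrt q)$. Put $\Xi'=\Omega-\vol_{P_0}$. Then
\[
\Xi'(P)=1-\vol_{P_0}(P)\geq c|\eta_P|^2 ,
\]
because $\vol_{P_0}(P)$ is at most the cosine of the largest principal angle between the two planes. By (b) we can write $\Xi'=\sum\xi'_{ab}\wedge\eta^a\wedge\eta^b$ and $\Xi=\sum\xi_{ab}\wedge dV^a\wedge dV^b$, with $1$-forms satisfying $\xi'_{ab}-\xi_{ab}=o(1)$. Hence
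\[
\Xi(P)\geq\bigl(c-o(1)\bigr)|dV_P|^2-K\sqrt q\,|dV_P|-Kq,
\]
which implies (\ref{positive}).

The terms of $\Xi$ containing $dw$ disappear in the limit. Indeed, integrating by parts as before,
\[
|T(\tilde f\,dw^a\wedge\zeta_a)|=|T(w^a\,d(\tilde f\zeta_a))|\leq o(h)\int\bigl(|dV_P|+h^{-1}|dV_P|^2\bigr)d\mu=o(\ep h^2).
\]
Now take $f\geq0$, multiply (\ref{positive}) by $\tilde f/(\ep h^2)$ and integrate. Using $q\leq h^2$, (\ref{limit}) and (\ref{measure}), we get
\[
S\bigl(f|n|\,(du^1\wedge du^2+\Lambda\alpha_\Sigma)\bigr)\geq0\qquad\text{for all }\Lambda\geq K .
\]
Since $\gamma$ is bounded on $\spt S$, for large $\Lambda$ the form $du^1\wedge du^2+\Lambda\alpha_\Sigma$ is positive on all $J_*$-complex lines there. So the tangent planes of $S$ carry the complex orientation.
\end{proof}

\subsection{Regularity and Uniqueness}

\begin{theorem}\label{unique}
Suppose that the $\ep_i$-instantons $T_i$ collapse to $m\Sigma$.
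\begin{enumerate}
\item If $m=1$, then for large $i$ we have $T_i=A_{\ep_i,\sigma_i}$, where $\sigma_i\to0$ and $\kappa_{\ep_i}(\sigma_i)=0$.
\item If $\Sigma$ is an $m$-nondegenerate torus of square zero, then $T_i=mA_{\ep_i,0}$ for large $i$.
\end{enumerate}
\end{theorem}

\begin{proof}
Write $h_i(\sigma)$ for the quantity $h$ formed from $T_i$ and $A_{\ep_i,\sigma}$, and let $\sigma_i$ minimize it on $\mathbb B$. Then $h_i(\sigma_i)\leq h_i(0)\to0$. The support of $\partial_0T_i$ projects onto $\Sigma$ and converges to $\Sigma$, so $V_{\ep_i,\sigma_i}(0,\cdot)\to0$ uniformly. By (\ref{close}), $\sigma_i=\Pi u_{\sigma_i}\to0$.

If $h_i(\sigma_i)=0$, then $\kappa_{\ep_i}(\sigma_i)=0$ and $\spt T_i\subset A_{\ep_i,\sigma_i}$. The constancy theorem then gives $T_i=mA_{\ep_i,\sigma_i}$. So assume that $h=h_i(\sigma_i)>0$ along a subsequence, and let $S$ be given by Proposition \ref{blowup}. A fibre of $N$ contains no closed curve, so each component of $S$ has positive degree over $\Sigma$.

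\emph{Case (i): $m=1$.} Then $S$ has one component, and its normalization maps biholomorphically to $\Sigma$. So $S$ is the graph of a smooth section $s$ with $Ds+\kappa_\infty=0$. Since $\kappa_\infty\in\ker D^*$, we conclude that $\kappa_\infty=0$ and $s\in\ker D$. Put $\sigma'=\sigma+hs$. By (\ref{close}),
\[
V_{\ep,\sigma'}-V_{\ep,\sigma}=h\,(s,0)+o(h),\qquad\kappa_\ep(\sigma')=\kappa_\ep(\sigma)+o(h)=o(h).
\]
Let $q'$ be the function $q$ for $\sigma'$. In the coordinates adapted to $\sigma$ we have $w=o(h)$ on $\spt T$, and so $q'\leq K|u-hs(z)|^2+o(h^2)$ there. Apply the first estimate of Proposition \ref{height} to $\sigma'$, and then (\ref{measure}) with $f=|u-s(z)|^2$, which vanishes on $\spt S$. We get
\[
h_i(\sigma')^2\leq\frac K\ep\int q'\,d\mu=o(h^2).
\]
This contradicts the choice of $\sigma_i$.

\emph{Case (ii): $\Sigma$ is an $m$-nondegenerate torus.} Now $D$ is bijective, so $\sigma=0$ and $\kappa=0$. The first and third estimates of Proposition \ref{height}, with (\ref{measure}), give $S(|u|^2|n|\alpha_\Sigma)>0$. So $S$ has a component $\Sigma'$ other than the zero section, of some degree $l\leq m$.

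In $N$ we have $[\Sigma']=l[\Sigma]$, so $\Sigma'\cdot\Sigma'=c_1(\Sigma')=0$. By the adjunction formula the normalization $\widetilde\Sigma$ of $\Sigma'$ has genus at most one. By the Riemann-Hurwitz formula, $\widetilde\Sigma\to\Sigma$ is an unbranched cover of degree $l$. The map $\widetilde\Sigma\to N$ is then a nonzero element of the kernel of the pullback of $D$. This contradicts $m$-nondegeneracy.
\end{proof}

\subsection{Counting Instantons}\label{counting}

Suppose that $Z=\emptyset$ and that $(J,\bx)$ is generic. Let $\Sigma$ be a component of an element of $\mathcal H(e,\bx)$. It is nondegenerate, so $\ker D^*=0$ and $\sigma\mapsto(u_\sigma(x))_{x\in\bx\cap\Sigma}$ is a local diffeomorphism at $0$. Shrink $\mathbb B$. By (\ref{close}), for small $\ep$ there is exactly one $\sigma\in\mathbb B$ such that $A_{\ep,\sigma}$ contains $\bx\cap\Sigma$, and this $\sigma$ is $O(\ep)$. We call this instanton $A_\ep(\Sigma)$.

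The weights can be read off from $A=A_\ep(\Sigma)$ itself. Let $L_A:\X\to\Y$ be the linearization of (\ref{eq}) at $A$, and let $\mathrm{ev}$ evaluate $u$ at the marked points of $\{0\}\times\Sigma$. Join $L_A\oplus\mathrm{ev}$ linearly to $L_D\oplus\mathrm{ev}$, and then deform $D$ to a complex linear operator. At the end of this path the kernel and cokernel are complex by Lemma \ref{linear}, which orients the determinant line. Since $\|L_A-L_D\|=O(\ep)$, the first segment consists of isomorphisms. In particular we obtain a sign $r(A,1)$. On the second segment, Lemma \ref{linear} identifies the determinant lines with those of the operators on $\Sigma$. So $r(A,1)=r(\Sigma,1)$.

For a multiply covered torus, the same argument applies after twisting by a real line bundle on $A\simeq\Sigma$. We define $r(A,m)$ from the four resulting signs by Taubes' formula. Then
\begin{equation}\label{weights}
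r(A_\ep(\Sigma),m)=r(\Sigma,m).
\end{equation}
The weight of a disjoint union $T=\sum m_jA_j$ is $r(T)=\prod r(A_j,m_j)$.

We can now state the main result.

\begin{theorem}\label{main}
Let $\Omega$ be a closed $G_2$-structure, and let $\{C_t\}$ be a family of closed connected coassociative submanifolds with nowhere vanishing normal velocity. Let $e\in H_2(C;\mathbb Z)$ satisfy $d(e)\geq0$ and (\ref{exc}), and let $(J,\bx)$ be generic. Denote by $\mathcal M_\ep(e,\bx)$ the set of all $\ep$-instantons of class $e$ whose support contains $\bx$. Then for all sufficiently small $\ep>0$ the map
\[
\mathcal H(e,\bx)\to\mathcal M_\ep(e,\bx),\qquad\sum m_j\Sigma_j\mapsto\sum m_jA_\ep(\Sigma_j)
\]
is a bijection, and
\[
\sum_{T\in\mathcal M_\ep(e,\bx)}r(T)=SW_C(e).
\]
\end{theorem}

\begin{proof}
The set $\mathcal H(e,\bx)$ is finite and $A_\ep(\Sigma)$ collapses to $\Sigma$, so the map is well defined and injective for small $\ep$.

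Suppose that $\ep_i\to0$ and that $T_i\in\mathcal M_{\ep_i}(e,\bx)$ lies outside its image. By Lemma \ref{lens} and Theorem \ref{compact}, a subsequence converges to a $J$-holomorphic cycle $S$ of class $e$. The supports converge, so $\bx\subset\spt S$. By Lemma \ref{dimcount}, $S=\sum m_j\Sigma_j$ lies in $\mathcal H(e,\bx)$.

The $\Sigma_j$ are disjoint. Hence for large $i$ the current $T_i$ is a sum of instantons $T_{i,j}$ with disjoint supports, where $T_{i,j}$ collapses to $m_j\Sigma_j$ and contains $\bx\cap\Sigma_j$. By Theorem \ref{unique}, $T_{i,j}=m_jA_{\ep_i}(\Sigma_j)$ for large $i$. This is a contradiction, so the map is onto.

The formula now follows from (\ref{weights}) and Theorem \ref{SWGr}.
\end{proof}

We end with the limits of this result. First, the bound on $\ep$ depends on $e$ and on $(J,\bx)$. Second, a torsion-free $\Omega$ need not induce a generic $J$. Theorems \ref{compact} and \ref{unique} apply to it as it stands, but in general the count is taken after the perturbation described in the appendix. To avoid this one would have to describe the instantons near singular curves, which we have not done. Third, when $Z\neq\emptyset$, Theorem \ref{compact} produces curves of finite $\omega$-area in $C\setminus Z$, as in Taubes' work \cite{Ta3}. Gerig \cite{Ge} recovers the Seiberg-Witten invariants modulo $2$ from related curves; see also \cite{CGV}. A count of instantons in this case would require gluing along $Z$, and that part of the conjecture remains open.

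\section{Appendix: Perturbing the Almost Complex Structure}

\begin{proposition}\label{perturb}
Suppose that $Z=\emptyset$, and let $J'$ be compatible with $\omega$ and close to $J$. There is a closed $G_2$-structure $\Omega'=\Omega+d\gamma$, with $\gamma$ supported near $C$, for which all $C_t$ with small $t$ are coassociative and the induced pair on $C$ is $(\omega,J')$. Moreover $\gamma\to0$ in $C^\infty$ as $J'\to J$.
\end{proposition}

\begin{proof}
Write $J'=\Phi^{-1}J\Phi$ with $\Phi=\exp(\omega^{-1}b)$, where $b$ is a small symmetric bilinear form on $TC$. Let $\chi$ be a cutoff function with small support which equals $1$ near $0$. Extend $\Phi$ to $TM|_{\mathcal C}$ as $\exp(\chi(t)\omega_t^{-1}b)$ on $TC_t$ and as the identity on the normal bundle of $C_t$. It preserves $T\mathcal C$ and $dt\wedge\omega_t$, so $\eta=\Phi^*\Omega-\Omega$ restricts to zero on $T\mathcal C$.

Thus $\eta=\eta_1+\eta_2$, where $\eta_j$ has $j$ factors $dw^a$. Extend these forms off $\mathcal C$ by a fixed linear rule. Let $R=w^a\partial/\partial w^a$, and put
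\[
\gamma=\chi(|w|)\,\iota_R\bigl(\eta_1+\tfrac12\eta_2\bigr).
\]
At points of $\mathcal C$ we have $d\gamma=\eta$, so $\Omega'=\Phi^*\Omega$ there. In particular $\Omega'$ restricts to $dt\wedge\omega_t$ on $\mathcal C$, and $n$ remains normal to $C$ with the same length. The induced almost complex structure is $\Phi^{-1}J\Phi=J'$. Finally $\Omega'$ is a $G_2$-structure, because this is an open condition on $3$-forms.
\end{proof}

\end{document}
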